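\documentclass[a4paper,11pt]{amsart}

\usepackage{hyperref}
\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\title[Determinants along congruence towers]{Determinant approximation fails along congruence towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\makeatletter
\let\c@equation=\c@theorem
\makeatother

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\C}{\mathbb C}
\newcommand*{\F}{\mathbb F}
\newcommand*{\cH}{\mathcal H}
\newcommand*{\ima}{\textup{i}}
\newcommand*{\fk}{\operatorname{det}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
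\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We show that L\"uck's determinant approximation conjecture fails along every \(p\)-adic congruence tower of every linear group in characteristic zero that is not virtually abelian. This includes free groups, hyperbolic \(3\)-manifold groups and cocompact arithmetic lattices. The cause is a family of exponentially small singular values, which also prevents the approximation of Novikov--Shubin numbers. Moreover, we find a finitely generated residually finite group for which the conjecture fails along every residual chain.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Consider a finite connected CW complex \(X\) whose fundamental group \(G\) is a subgroup of \(\GL_d(\Z_p)\). The subgroups
\[ G_k = \{ g \in G : g \equiv 1 \bmod p^k \} \]
form the \emph{congruence tower} of \(G\). They define finite Galois coverings \(X_k\) of \(X\), whose normalized Betti numbers tend to the \(L^2\)-Betti numbers of the universal covering \(\widetilde X\) by L\"uck's theorem \cite{Lueck:Approx}. One would like to recover the finer invariants in the same way: the \(L^2\)-torsion \(\rho^{(2)}(\widetilde X)\) from the cellular torsions \(\rho(X_k)\), and the Novikov--Shubin numbers \(\alpha^{(2)}_j(\widetilde X)\) from Kammeyer's alpha numbers \(\alpha_j(X_k)\). We show that both attempts fail as soon as \(G\) has no abelian subgroup of finite index.

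\begin{theorem} \label{thm:spaces}
Let \(G \le \GL_d(\Z_p)\) be finitely presented and not virtually abelian. Then \(G\) is the fundamental group of a finite \(4\)-dimensional CW complex \(X\) with
\[ \liminf_{k \to \infty} \frac{\rho(X_k)}{[G:G_k]} > \rho^{(2)}(\widetilde X) \quad \text{and} \quad \lim_{k \to \infty} \alpha_4(X_k) = 0 < \alpha^{(2)}_4(\widetilde X) \le 1. \]
\end{theorem}

\noindent Both statements come from one explicit element of the group ring \(\Z G\).

\subsection{The determinant approximation conjecture}

All discrete groups in this paper are countable. Let \(A\) be a matrix over \(\Q G\) and let \(F_A\) be the spectral distribution function of the operator it induces on \(\ell^2\)-spaces. The \emph{Fuglede--Kadison determinant} and, if there is no spectral gap at zero, the \emph{Novikov--Shubin number} of \(A\) are
\[ \fk_G(A) = \exp \int_{0^+}^\infty \log \lambda \, \mathrm d F_A(\lambda), \qquad \alpha^{(2)}(A) = \liminf_{\lambda \to 0^+} \frac{\log (F_A(\lambda) - F_A(0))}{\log \lambda}. \]
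For a linear map \(T\) of finite dimensional Hilbert spaces, let \(\Delta(T)\) be the product of the positive singular values of \(T\). If \(N \le G\) is normal of finite index, the regular representation of \(G/N\) turns the reduction \(A_N\) into such a map, and
\[ \fk_{G/N}(A_N) = \Delta(A_N)^{1/[G:N]}. \]
If \(\sigma^+\) is the least positive singular value of \(A_N\) and \(m^+\) is its multiplicity, the \emph{alpha number} of \cite{Kammeyer:NS} is \(\alpha(A_N) = \log (m^+/[G:N]) / \log \sigma^+\).

For spaces, one applies these definitions to the cellular differentials \(d_j\). In particular, \(\rho^{(2)}(\widetilde X) = \sum_j (-1)^{j+1} \log \fk_G(d_j)\), and \(\rho(X_k)\) is the same sum formed with \(\Delta\) and the differentials of \(X_k\).

A \emph{residual chain} is a descending sequence \((G_k)\) of finite index normal subgroups with trivial intersection. We abbreviate \(A_k = A_{G_k}\). The following statement goes back to \cite[Question~13.52]{Lueck:Book}; see also \cite{Lueck:Survey}.

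\begin{conjecture} \label{conj:det}
For every residual chain \((G_k)\) in \(G\) and every matrix \(A\) over \(\Q G\) we have \(\lim_{k \to \infty} \fk_{G/G_k}(A_k) = \fk_G(A)\).
\end{conjecture}

\noindent For virtually cyclic groups, this is a theorem of Schmidt \cite[Lemma~21.8]{Schmidt}. It rests on lower bounds for linear forms in logarithms. Kammeyer \cite{Kammeyer:NS} used such bounds to show, for the same groups and for rational matrices without spectral gap, that the alpha numbers have positive lower limit. Work of Dimitrov \cite{Dimitrov} settles the conjecture for chains of the form \(n_k\Z^r \le \Z^r\).

Hayes \cite{Hayes} suspected that the conjecture is false in general, and Kammeyer \cite{Kammeyer:Counter} recently confirmed this with a counterexample over the integral Heisenberg group. It builds on Boschheidgen's observation \cite{Boschheidgen} that the difference of the two generators acts nilpotently on a large part of the regular representation of the congruence quotients. The argument uses the Heisenberg relations, so it says nothing about free groups, hyperbolic groups or cocompact lattices, none of which contain a Heisenberg subgroup. Because of the Bergeron--Venkatesh conjecture \cite{BV} on torsion growth in congruence towers, lattices in semisimple Lie groups are singled out in \cite{Kammeyer:Counter} as a case of particular interest.

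\subsection{Congruence towers}

Write a nonzero matrix \(X \in M_d(\Z_p)\) as \(X = p^{v(X)} X_0\) with \(X_0 \not\equiv 0 \bmod p\). We denote by \([X]\) the line in \(M_d(\F_p)\) spanned by the reduction of \(X_0\).

\begin{definition}
A pair \(a, c \in 1 + 2pM_d(\Z_p)\) is \emph{admissible} if \(ac \neq ca\) and \([ac - ca] \neq [a-1]\).
\end{definition}

\noindent For any two group elements or unitary operators \(a\) and \(c\) we set
\[ f(a,c) = (1-a)(1-2c)(1-a). \]

\begin{theorem} \label{thm:main}
Let \(G \le \GL_d(\Z_p)\) be not virtually abelian. Then \(G\) contains an admissible pair. Given any admissible pair \(a, c \in G\), set \(f = f(a,c)\) and
\[ s = v(a-1), \quad t = v(ac-ca), \quad \delta = \left(1 - \tfrac1p\right) p^{s-t}, \quad n_k = p^{k-t}. \]
Then the following holds along the congruence tower.
\begin{enumerate}[(i)]
\item \label{item:det} We have \(\fk_G(f) = 2\) but \(\limsup_{k \to \infty} \fk_{G/G_k}(f_k) \le 2^{1-\delta}\).
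\item \label{item:small} For \(k > t\), at least \(\delta [G:G_k]/n_k\) singular values of \(f_k\) lie in \((0, 2^{4-n_k}]\).
\item \label{item:alpha} We have \(\frac12 \le \alpha^{(2)}(f) \le 1\) but \(\lim_{k \to \infty} \alpha(f_k) = 0\).
\end{enumerate}
\end{theorem}

\noindent For example, take \(G = \SL_2(\Z)\) and \(p = 2\), with \(a = \left(\begin{smallmatrix} 1 & 4 \\ 0 & 1\end{smallmatrix}\right)\) and \(c = \left(\begin{smallmatrix} 1 & 0 \\ 4 & 1\end{smallmatrix}\right)\). Then \(f\) has determinant \(2\), while its determinants over \(\SL_2(\Z/2^k)\) have upper limit at most \(2^{7/8}\).

Part \eqref{item:small} shows that the uniform estimate \(F_{A_k}(\lambda) - F_{A_k}(0) \le C/\lvert \log \lambda \rvert\) behind L\"uck's approximation theorem has the optimal order in each of these towers. Grabowski \cite{Grabowski} had shown for wreath products that it is close to optimal.

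By Cassels' embedding theorem \cite{Cassels}, a finitely generated subgroup of \(\GL_d(\C)\) embeds in \(\GL_d(\Z_p)\) for infinitely many \(p\). So Conjecture~\ref{conj:det} is false for every lattice in a connected noncompact linear semisimple Lie group. Together with Dimitrov's theorem, which provides the ``if'' part, we obtain a characterization.

\begin{corollary} \label{cor:iff}
A finitely generated linear group in characteristic zero has an embedding in some \(\GL_d(\Z_p)\) whose congruence tower satisfies Conjecture~\ref{conj:det} if and only if it is virtually abelian.
\end{corollary}

\noindent The constant \(\delta\) is small. For arithmetic groups, however, a suitable matrix loses almost all of its determinant. Recall that integer matrices have determinant at least one in every finite quotient.

\begin{theorem} \label{thm:arithmetic}
Let \(\mathbf G \le \GL_d\) be a connected almost \(\Q\)-simple \(\Q\)-group with \(\mathbf G(\R)\) noncompact and let \(G \le \mathbf G(\Z)\) have finite index. For infinitely many primes \(p\) there is a square matrix \(A\) over \(\Z G\) such that the principal congruence subgroups \(G_k\) of level \(p^k\) satisfy
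\[ \fk_G(A) = 2 \quad \text{and} \quad \limsup_{k \to \infty} \fk_{G/G_k}(A_k) \le 2^{2/p}. \]
\end{theorem}

\noindent Nor is it essential that the \(p\)-adic representation be faithful.

\begin{theorem} \label{thm:nonlinear}
Suppose that \(G\) is virtually residually \(p\) and has a homomorphism to \(\GL_d(\Z_p)\) whose image is not virtually abelian. Then there are \(f \in \Z G\) and a residual chain in \(G\) for which \eqref{item:det} and \eqref{item:small} of Theorem~\ref{thm:main} hold with suitable \(s\) and \(t\).
\end{theorem}

\noindent By \cite{Paris}, this applies to \(\operatorname{Out}(F_r)\) for \(r \ge 2\) and to the mapping class groups of closed orientable surfaces of positive genus, with their actions on first homology.

\subsection{The full residual system}

One might hope to rescue the conjecture by using the \emph{full residual system} \(\mathcal F\), the directed set of all finite index normal subgroups of \(G\). This is the setting of \cite{Kammeyer:NS}. There it is shown for virtually cyclic groups that the lower limit of the alpha numbers over \(\mathcal F\) can be too small, whereas the upper limit is the Novikov--Shubin number. For determinants, the lower limit fails as badly as possible already for free groups.

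\begin{theorem} \label{thm:interval}
Let \(G\) be a residually finite group that surjects onto \(\Z \wr \Z\). Then there is \(f \in \Z G\) with \(\fk_G(f) = 2\) such that the set of cluster points of the net \((\fk_{G/N}(f_N))_{N \in \mathcal F}\) is the interval \([1,2]\).
\end{theorem}

\noindent In general the upper limit fails as well, and then no choice of chain helps.

\begin{theorem} \label{thm:everychain}
For every prime \(p\) there are a residually finite group \(G\) with two generators and \(f \in \Z G\) with \(\fk_G(f) = 2\) such that \(\fk_{G/N}(f_N)\) converges to \(2^{1/(p+1)}\) along \(\mathcal F\) and along every residual chain.
\end{theorem}

\subsection{The role of the kernel}

The element \(f\) acts injectively on \(\ell^2 G\). Unlike those in \cite{Kammeyer:Counter}, its reductions have a kernel, which in Theorem~\ref{thm:main} has relative dimension \(O(p^{-k})\). Our method needs this kernel. We do not know whether Conjecture~\ref{conj:det} holds along congruence towers of cocompact lattices for square matrices all of whose reductions are invertible. We also do not decide the conjecture for arbitrary chains in \(\Z^2\).

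The complexes in Theorem~\ref{thm:spaces} are not aspherical, so the Bergeron--Venkatesh conjecture is not refuted. Our results do show that a proof of it cannot rely on a bound for small singular values that holds for all complexes over the given congruence tower.

\subsection{Outline and organization of the paper}

On a cycle of length \(n\), the operator \(1 - 2c\) has determinant \(\pm(2^n - 1)\). If one vertex is deleted, the determinant drops to one. The two factors \(1-a\) in \(f\) delete the vectors fixed by \(a\). If \(a\) has order \(q\), these make up only the fraction \(1/q\) of the regular representation. But each of them costs a factor of about \(2^n\) if its \(c\)-orbit stays orthogonal to the fixed vectors until step \(n\). So the loss is macroscopic when \(n\) is comparable to \(q\). We show that the last nontrivial commutators \([a^m, c^j]\) in a congruence quotient force exactly this behavior.

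Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:finite} makes the above argument precise in a single finite group. Section~\ref{sec:linear} supplies the \(p\)-adic commutator calculation and proves Theorems~\ref{thm:main}, \ref{thm:spaces} and~\ref{thm:nonlinear} and Corollary~\ref{cor:iff}. Section~\ref{sec:arithmetic} treats arithmetic groups, and Section~\ref{sec:full} the full residual system.

\section{Preliminaries} \label{sec:prelim}

\subsection{Some facts about \(L^2\)-invariants}

For every residual chain and every matrix \(A\) over \(\Q G\), one half of Conjecture~\ref{conj:det} is known \cite[Proposition~5.47]{Kammeyer:Book}:
\begin{equation} \label{eq:semicont}
\limsup_{k \to \infty} \fk_{G/G_k}(A_k) \le \fk_G(A).
\end{equation}
Left and right multiplication by a matrix have the same nonzero spectral data. From now on we let group rings act from the left.

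\begin{lemma} \label{lem:infinite}
If \(a, c \in G\) have infinite order, then \(f = f(a,c)\) is injective on \(\ell^2 G\) with \(\fk_G(f) = 2\) and \(\frac12 \le \alpha^{(2)}(f) \le 1\).
\end{lemma}

\begin{proof}
The three factors of \(f\) are induced from infinite cyclic subgroups. So they are injective with dense image, and their determinants are the Mahler measures \(1\), \(2\) and \(1\). The determinant is multiplicative for such operators; see \cite[Theorem~3.14 and Example~3.22]{Lueck:Book}. Since \(\|x\| \le \|(1-2c)x\| \le 3\|x\|\), the composition estimates of \cite[Lemma~2.13]{Lueck:Book} give
\[ F_{1-a}(\lambda/6) \le F_f(\lambda) \le 2F_{1-a}(\sqrt\lambda). \]
Finally, \(F_{1-a}(\lambda) = \frac2\pi \arcsin \frac\lambda2\) for \(0 \le \lambda \le 2\).
\end{proof}

\subsection{Products of singular values}

We list singular values in nonincreasing order and count them with multiplicity. Recall that \(\sigma_j(XTY) \le \|X\| \|Y\| \sigma_j(T)\). If \(X\) and \(Y\) are invertible, the ranks of \(T\) and \(XTY\) agree. So if \(T\) has \(\kappa\) singular values in \((0,\varepsilon]\), then \(XTY\) has at least \(\kappa\) singular values in \((0, \|X\|\|Y\|\varepsilon]\).

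\begin{lemma} \label{lem:linalg}
Let \(T, X, Y\) be operators on \(\C^D\), with \(X\) and \(Y\) invertible.
\begin{enumerate}[(i)]
\item \label{item:equiv} If \(b = \dim \ker T\), then
\[ \Delta(XTY) \le \lvert\det X\rvert \, \lvert\det Y\rvert \, (\|X^{-1}\| \|Y^{-1}\|)^b \, \Delta(T). \]
\item \label{item:perturb} Let \(T = X - \Pi\) for an orthogonal projection \(\Pi\) of rank \(r\), and let \(B \ge \max\{1, \|X^{-1}\|\}\). If \(T\) has at least \(\kappa\) singular values in \((0,\varepsilon]\), then
\[ \Delta(T) \le \lvert \det X \rvert \, (2B^2)^r (B\varepsilon)^\kappa. \]
\item \label{item:integer} If \(T\) is an integer matrix and \(V \subset \C^D\) is a subspace defined over \(\Q\) that is invariant under \(T\) and \(T^*\), then \(\Delta(T|_V) \ge 1\).
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{item:equiv}, note that \(\Delta(T) = \|\Lambda^{D-b} T\|\), and likewise for \(XTY\). The norm of \(\Lambda^{D-b}X\) is \(\lvert \det X \rvert\) divided by the \(b\) smallest singular values of \(X\), so it is at most \(\lvert \det X\rvert \|X^{-1}\|^b\).

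For \eqref{item:perturb}, put \(S = X^{-1}T = 1 - X^{-1}\Pi\). This operator is the identity on a subspace of codimension \(r\). Hence its kernel has dimension at most \(r\), and at most \(r\) of its singular values exceed one. All its singular values are at most \(2B\), and at least \(\kappa\) of them lie in \((0,B\varepsilon]\). Thus \(\Delta(S) \le (2B)^r(B\varepsilon)^\kappa\). Now apply \eqref{item:equiv} to \(T = XS\).

In \eqref{item:integer}, the operator \(T^*T|_V\) preserves the lattice \(V \cap \Z^D\), which spans \(V\). So its characteristic polynomial has integer coefficients, and the last nonzero one is \(\pm\Delta(T|_V)^2\).
\end{proof}

\section{The case of a finite group} \label{sec:finite}

\noindent Let \(a\) and \(c\) be unitary operators on a finite dimensional Hilbert space \(\cH\). Let \(K = \ker(1-a)\), let \(P\) be the orthogonal projection onto \(K\), and set
\[ g = 1 - 2c, \qquad h = (1-P)g(1-P), \qquad u = 1 - a + P. \]
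Then \(u\) is invertible with \(\|u\| \le 2\), and \(1-a = u(1-P) = (1-P)u\). Therefore
\[ f = f(a,c) = uhu. \]
We keep this notation for the rest of the paper. For a finite group \(Q\) and \(a, c \in Q\), we use it with \(\cH = \C Q\).

\subsection{Deleting the fixed vectors}

We first check that \(f\) and \(h\) have almost the same determinant.

\begin{lemma} \label{lem:compare}
Let \(Q\) be a finite group, let \(a, c \in Q\) and suppose \(a\) has order \(q \ge 2\). Then \(\lvert \det u \rvert = q^{|Q|/q}\), \(\|u^{-1}\| \le q\) and
\[ \left\lvert \log \fk_Q(f) - \frac{\log \Delta(h)}{|Q|} \right\rvert \le \frac{6 \log q}{q}. \]
\end{lemma}

\begin{proof}
Every \(q\)-th root of unity \(\zeta\) is an eigenvalue of \(a\) with multiplicity \(|Q|/q\). We have \(\prod_{\zeta \neq 1} (1-\zeta) = q\), and \(|1-\zeta| \ge 4/q\) for \(\zeta \ne 1\). This gives the claims on \(u\). Since \(g\) is invertible, \(\dim \ker h \le 2|Q|/q\). Now apply Lemma~\ref{lem:linalg}\,\eqref{item:equiv} to \(f = uhu\) and to \(h = u^{-1}fu^{-1}\), using \(\|u\| \le 2 \le q\).
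\end{proof}

\noindent The simplest situation is the one from the introduction.

\begin{lemma} \label{lem:cycle}
Let \((w_i)_{i \in \Z/L}\) be orthonormal vectors with \(cw_i = w_{i+1}\), each of which lies in \(K\) or in \(K^\perp\). Then their span \(W\) reduces \(h\). We have \(\Delta(h|_W) = 1\) if some \(w_i\) lies in \(K\), and \(\Delta(h|_W) = 2^L - 1\) otherwise.
\end{lemma}

\begin{proof}
The space \(W\) reduces both \(c\) and \(P\). In the first case \((1-P)c(1-P)\) is nilpotent on \(W\). So \(h\) is zero on \(W \cap K\) and unipotent on \(W \cap K^\perp\). In the second case \(h|_W = g|_W\) has determinant \(1 - 2^L\).
\end{proof}

\noindent In a congruence quotient we cannot expect to decompose all of \(\cH\) into such cycles. It suffices to control a part of \(K\).

\begin{definition}
A subspace \(K_0 \subset K\) has \emph{return time} \(n \ge 2\) if \(c^nK_0 = K_0\) and \(c^jK_0 \perp K\) for \(0 < j < n\).
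\end{definition}

\begin{proposition} \label{prop:return}
Suppose \(K_0\) has return time \(n\) and dimension \(\kappa\). Then \(f\) has at least \(\kappa\) singular values in \((0,2^{4-n}]\), and
\[ \Delta(h) \le \frac{\lvert \det g \rvert}{(2^n-1)^\kappa}. \]
\end{proposition}

\begin{proof}
The spaces \(K_0, cK_0, \ldots, c^{n-1}K_0\) are pairwise orthogonal, and their sum \(W\) reduces both \(c\) and \(P\). The operator \(h\) vanishes on \(K_0\). It sends \(x \in c^jK_0\) to \(x - 2cx\) if \(1 \le j \le n-2\), and to \(x\) if \(j = n-1\). So on \(cK_0 \oplus \cdots \oplus c^{n-1}K_0\) it is the orthogonal sum of \(\kappa\) copies of \(J = 1 - 2S\), where \(S\) is the nilpotent shift on \(\C^{n-1}\).

The matrix \(J^{-1}\) has an entry \(2^{n-2}\), so \(J\) has a singular value in \((0, 2^{2-n}]\). As \(f = uhu\) and \(\|u\| \le 2\), the first claim follows.

Since \(\det J = 1\), we have \(\Delta(h) = \Delta(h|_{W^\perp})\). On \(W^\perp\) the singular values of \(h\) are bounded by the corresponding singular values of \(g\), all of which are at least one. Hence \(\Delta(h) \le \lvert \det g|_{W^\perp} \rvert\). It remains to note that
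\[ \lvert \det g|_W \rvert = \lvert \det (1 - 2^nc^n)|_{K_0} \rvert \ge (2^n-1)^\kappa \]
because \(c^n\) is unitary.
\end{proof}

\subsection{Return times from commutators}

Long return times can be read off from the multiplication in \(Q\).

\begin{proposition} \label{prop:commutator}
Let \(Q\) be a finite group, let \(a, c \in Q\), let \(q\) be the order of \(a\) and let \(n \ge p\) be a power of a prime \(p\). Suppose \(z \in Q \setminus \langle a \rangle\) has order \(p\), commutes with \(a\) and \(c\), and satisfies
\begin{equation} \label{eq:relation}
a^mc^j = c^ja^mz^{pmj/n} \quad \text{for all } m, j \ge 1 \text{ with } n \mid pmj.
\end{equation}
Then for every \(p\)-th root of unity \(\zeta \neq 1\), the space \(K_\zeta = \{ x \in K : zx = \zeta x \}\) has dimension \(|Q|/(pq)\) and return time \(n\). Consequently, \(f\) has at least \((1-\frac1p)|Q|/q\) singular values in \((0,2^{4-n}]\), and
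\begin{equation} \label{eq:finitebound}
\log \fk_Q(f) \le \log 2 - \left(1 - \frac1p\right) \frac{\log(2^n-1)}{q} + \frac{6 \log q}{q}.
\end{equation}
\end{proposition}

\begin{proof}
The subgroup \(\langle a, z \rangle = \langle a \rangle \times \langle z \rangle\) has order \(pq\), so each of its characters occurs \(|Q|/(pq)\) times in \(\C Q\). Taking \(m = 1\) and \(j = n\) in \eqref{eq:relation} shows that \(c^n\) commutes with \(a\). It also commutes with \(z\), so \(c^nK_\zeta = K_\zeta\).

Let \(0 < j < n\) and write \(j = p^ij'\) with \(p \nmid j'\). Then \(m = n/p^{i+1}\) is an integer, and for \(x \in K_\zeta\) relation \eqref{eq:relation} gives
\[ a^m c^j x = c^j a^m z^{j'} x = \zeta^{j'} c^j x. \]
Since \(\zeta^{j'} \neq 1\), while the unitary \(a^m\) is the identity on \(K\), we get \(c^jx \perp K\).

The sum of the \(K_\zeta\) over \(\zeta \ne 1\) therefore has return time \(n\) and dimension \((1-\frac1p)|Q|/q\). If \(c\) has order \(o\), then \(\lvert \det g \rvert = (2^o-1)^{|Q|/o} \le 2^{|Q|}\). Moreover \(q \ge 2\), since \(a\) does not commute with \(c^{n/p}\). So Proposition~\ref{prop:return} and Lemma~\ref{lem:compare} give the remaining claims.
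\end{proof}

\section{The case of a linear group} \label{sec:linear}

\subsection{Commutators of \(p\)-adic matrices}

Relation \eqref{eq:relation} only involves commutators that are about to become trivial. For these, a first order expansion is exact in the quotient.

\begin{lemma} \label{lem:expansion}
Let \(a, c \in 1 + 2pM_d(\Z_p)\) and suppose \(Z = ac - ca \neq 0\). Then for all \(m, j \ge 1\) we have
\begin{align*}
a^m - 1 &\equiv m(a-1) && \bmod p^{v(m) + v(a-1) + 1}, \\
a^mc^j - c^ja^m &\equiv mjZ && \bmod p^{v(mj) + v(Z) + 1}.
\end{align*}
In particular, \(a\) and \(c\) have infinite order.
\end{lemma}

\begin{proof}
Write \(a = 1 + A\) and \(c = 1 + C\), so that \(Z = AC - CA\). Set \(\epsilon_r = (r-1)v(2p) - v(r)\). Then \(\epsilon_1 = 0\) and \(\epsilon_r \ge 1\) for \(r \ge 2\). The identity \(r\binom mr = m\binom{m-1}{r-1}\) shows that \(\binom mr\) has valuation at least \(v(m) - v(r)\). So \(\binom mr A^r\) has valuation at least \(v(m) + v(A) + \epsilon_r\), which proves the first congruence. Next,
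\[ a^mc^j - c^ja^m = \sum_{r, r' \ge 1} \binom mr \binom j{r'} (A^rC^{r'} - C^{r'}A^r). \]
Moving the factors past each other one at a time, we write \(A^rC^{r'} - C^{r'}A^r\) as a sum of products, each with one factor \(Z\) and \(r + r' - 2\) factors \(A\) or \(C\). Hence the term indexed by \((r,r')\) has valuation at least \(v(mj) + v(Z) + \epsilon_r + \epsilon_{r'}\). This proves the second congruence.
\end{proof}

\begin{lemma} \label{lem:admissible}
If \(G \le \GL_d(\Z_p)\) is not virtually abelian, then it contains an admissible pair.
\end{lemma}

\begin{proof}
The subgroup \(G \cap (1 + 2pM_d(\Z_p))\) has finite index and so is not abelian. Among its noncommuting pairs, choose \(a, c\) such that the nonnegative integer
\[ \nu(a,c) = v(ac-ca) - v(a-1) - v(c-1) \]
is minimal. By Lemma~\ref{lem:expansion}, replacing \(a\) or \(c\) by its \(p\)-th power gives a noncommuting pair with the same \(\nu\). So we may assume \(v(a-1) = v(c-1) = s\).

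Suppose \([a-1] = [c-1]\). Then \(c' = ca^m\) is congruent to \(1\) modulo \(p^{s+1}\) for some \(m \ge 1\). But \(ac' - c'a = (ac-ca)a^m\) has the same valuation as \(ac - ca\), so \(\nu(a,c') < \nu(a,c)\). This is a contradiction. Hence the lines \([a-1]\) and \([c-1]\) are different, and one of them differs from \([ac-ca]\). So \((a,c)\) or \((c,a)\) is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Admissible pairs exist by Lemma~\ref{lem:admissible}. The statements on \(\fk_G(f)\) and \(\alpha^{(2)}(f)\) follow from Lemmas~\ref{lem:infinite} and~\ref{lem:expansion}.

Let \(k > t\), so that also \(k > s\) and \(k \ge 2\). View \(Q = G/G_k\) as a subgroup of \(\GL_d(\Z/p^k)\). Set \(n = n_k\) and \(Z = ac - ca\), and let
\[ z = 1 + \tfrac np Z \in \GL_d(\Z/p^k). \]
The matrix \(\frac npZ\) has valuation \(k-1\). So \(z\) has order \(p\) and commutes with every matrix congruent to \(1\) modulo \(p\). If \(n \mid pmj\), then Lemma~\ref{lem:expansion} gives
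\[ a^mc^j = c^ja^m + mjZ = c^ja^m(1 + mjZ) = c^ja^mz^{pmj/n} \]
modulo \(p^k\). Here the second equality holds because \(mjZ \equiv 0 \bmod p^{k-1}\) and \(c^ja^m \equiv 1 \bmod p\). This is \eqref{eq:relation}, and it also shows \(z \in Q\).

Again by Lemma~\ref{lem:expansion}, the order of \(a\) in \(Q\) is \(q = p^{k-s}\), and the subgroup of order \(p\) in \(\langle a \rangle\) is generated by \(1 + \frac qp(a-1)\). Since \([Z] \neq [a-1]\), it does not contain \(z\).

Thus Proposition~\ref{prop:commutator} applies, and \((1-\frac1p)/q = \delta/n\). This gives \eqref{item:small}, and \eqref{item:det} follows from \eqref{eq:finitebound} as \(k \to \infty\). Finally \(|Q| \le p^{d^2k}\), so for large \(k\) part \eqref{item:small} yields
\[ 0 \le \alpha(f_k) \le \frac{d^2k \log p}{(p^{k-t} - 4)\log 2}, \]
which proves \eqref{item:alpha}.
\end{proof}

\subsection{Spaces and unfaithful representations}

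\begin{proof}[Proof of Theorem~\ref{thm:spaces}]
Let \(Y\) be a finite presentation complex of \(G\) and let \(f\) be as in Theorem~\ref{thm:main}. Form \(X\) by attaching a \(4\)-cell to \(Y \vee S^3\) along \(f \cdot [S^3] \in \pi_3(Y \vee S^3)\). In the cellular chain complex of \(\widetilde X\) we have \(d_3 = 0\) and \(d_4 = f\). So the claim on alpha numbers is Theorem~\ref{thm:main}\,\eqref{item:alpha}.

All \(\fk_G(d_j)\) are at least one by \eqref{eq:semicont} and Lemma~\ref{lem:linalg}\,\eqref{item:integer}, so \(\rho^{(2)}(\widetilde X)\) is finite. The first differential satisfies Conjecture~\ref{conj:det} by \cite[Section~3]{KochLueck}. The differentials \(d_2\) and \(d_4\) both enter the torsion with a minus sign. Applying \eqref{eq:semicont} to \(d_2\) and Theorem~\ref{thm:main}\,\eqref{item:det} to \(d_4\), we obtain
\[ \liminf_{k \to \infty} \frac{\rho(X_k)}{[G:G_k]} \ge \rho^{(2)}(\widetilde X) + \delta \log 2. \qedhere \]
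\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
Let \(\pi \colon G \to \GL_d(\Z_p)\) be the homomorphism and let \(G'\) be a residually \(p\) normal subgroup of finite index. By Lemma~\ref{lem:admissible} there are \(a, c \in G'\) whose images form an admissible pair. Let \(s\) and \(t\) be the invariants of this pair and set \(f = f(a,c)\).

Choose a residual chain \((N_k)_{k > t}\) of subgroups of \(p\)-power index in \(G'\). Intersecting each with its finitely many conjugates, we make them normal in \(G\). Starting with \(G'\) and repeating terms, we arrange that the exponent \(p^{e_k}\) of \(G'/N_k\) satisfies \(2e_k \le k - t - 1\). Let \(G_k\) be the kernel of
\[ G \longrightarrow \GL_d(\Z/p^k) \times G/N_k. \]
These kernels form a residual chain. If \(p^{k-t} \mid pmj\), then \(p^{e_k}\) divides \(m\) or \(j\), so \(a^m\) and \(c^j\) commute in \(G/N_k\). Hence \eqref{eq:relation} holds in \(G/G_k\) for the element \((z,1)\), with \(z\) as in the proof of Theorem~\ref{thm:main}. The order of \(a\) in \(G/G_k\) is still \(p^{k-s}\), and \((z,1) \notin \langle a \rangle\). Proposition~\ref{prop:commutator} and Lemma~\ref{lem:infinite} apply as before.
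\end{proof}

\subsection{Virtually abelian groups}

Let \(\mu_N\) be the group of \(N\)-th roots of unity. Dimitrov's theorem \cite[Theorem~1]{Dimitrov} says that every nonzero \(R \in \Z[x_1^{\pm1}, \ldots, x_r^{\pm1}]\) satisfies
\begin{equation} \label{eq:dimitrov}
\lim_{N \to \infty} \frac1{N^r} \sum_{\zeta \in \mu_N^r,\ R(\zeta) \neq 0} \log |R(\zeta)| = \int_{(S^1)^r} \log |R|.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
The ``only if'' part follows from Theorem~\ref{thm:main}. Conversely, let \(L \cong \Z^r\) be a normal subgroup of finite index in \(G\). Embed \(L\) in \(\GL_{r+1}(\Z)\) as the group of translations and induce this representation to \(G\). Elements outside \(L\) then have zero diagonal blocks. So the representation is faithful, and its congruence tower is \(G_k = p^kL\) for \(k \ge 1\).

Restriction from \(G\) to \(L\) raises all determinants to the power \([G:L]\); see \cite[Theorem~3.14]{Lueck:Book}. Clearing denominators does not affect convergence, because normalized ranks converge by \cite{Lueck:Approx}. It is therefore enough to treat a matrix \(A\) over \(\Z L\). We view it as a function on \((S^1)^r\).

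Let \(R_j\) be the \(j\)-th elementary symmetric function of the eigenvalues of \(AA^*\). This is an integer Laurent polynomial. Let \(b\) be the generic rank of \(A\) and let \(b(\zeta)\) be the rank of \(A(\zeta)\). With \(N = p^k\), Fourier transformation gives
\[ 2\log \fk_L(A) = \int_{(S^1)^r} \log R_b, \qquad \Delta(A_k)^2 = \prod_{\zeta \in \mu_N^r} R_{b(\zeta)}(\zeta). \]
The product of the factors with \(b(\zeta) < b\) is a positive Galois invariant algebraic integer, so it is at least one. The other factors are those with \(R_b(\zeta) \neq 0\). Hence \eqref{eq:dimitrov} gives \(\liminf_k \fk_{L/G_k}(A_k) \ge \fk_L(A)\), and \eqref{eq:semicont} completes the proof.
\end{proof}

\section{The case of an arithmetic group} \label{sec:arithmetic}

\noindent One element \(a\) cuts the \(c\)-cycles in a part of the regular representation of relative dimension \(\delta\). To prove Theorem~\ref{thm:arithmetic}, we use \(p-1\) elements whose parts are mutually orthogonal and together fill almost everything.

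\begin{proposition} \label{prop:triple}
Let \(p\) be odd and let \(G \le \GL_d(\Z_p)\). Suppose the image of the homomorphism \(G_1 \to M_d(\F_p)\), \(1 + pX \mapsto X \bmod p\), contains linearly independent \(X, Y\) and an element \(H\) with \([H,X] = 2X\) and \([H,Y] = -2Y\). Then there is a square matrix \(A\) over \(\Z G\) with \(\fk_G(A) = 2\) and
\[ \limsup_{k \to \infty} \fk_{G/G_k}(A_k) \le 2^{1 - (1-1/p)^2}. \]
\end{proposition}

\begin{proof}
Choose \(c \in G_1\) mapping to \(H\) and, for \(\tau \in \F_p^\times\), choose \(a_\tau \in G_1\) mapping to \(X + \tau Y\). Then
\[ a_\tau c - ca_\tau \equiv p^2(-2X + 2\tau Y) \mod p^3. \]
So each pair \((a_\tau,c)\) is admissible with \(s = 1\) and \(t = 2\). Let \(D = \diag(1-a_\tau)_\tau\), let \(U = (1, \ldots, 1)\) be the row of length \(p-1\), and set
\[ A = \begin{pmatrix} D & 0 & 0 \\ U & 1-2c & 0 \\ 0 & U^\top & D \end{pmatrix}. \]
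This matrix is triangular and its diagonal entries are injective with dense image. So \(\fk_G(A) = 2\) by \cite[Theorem~3.14]{Lueck:Book}.

Let \(k \ge 3\) and put \(Q = G/G_k\), \(q = p^{k-1}\) and \(n = p^{k-2}\). In what follows, \(C\) and the implied constants depend only on \(p\). By Lemma~\ref{lem:expansion}, the matrices \(x = 1 + p^{k-1}X\) and \(y = 1 + p^{k-1}Y\) are \(n\)-th powers of elements of \(G_1/G_k\), and \(a_\tau^n = xy^\tau\). They generate a central subgroup of order \(p^2\) in \(G_1/G_k\). The element \(z\) attached to \((a_\tau,c)\) in the proof of Theorem~\ref{thm:main} is \(z_\tau = x^{-2}y^{2\tau}\).

For \(\alpha, \beta \in \F_p\), let \(\cH_{\alpha,\beta} \subset \C Q\) be the subspace on which \(x\) and \(y\) act as \(e^{2\pi\ima\alpha/p}\) and \(e^{2\pi\ima\beta/p}\). These subspaces are pairwise orthogonal and reduce \(c\) and all \(a_\tau\). Suppose \(\alpha\beta \neq 0\). Then exactly one \(\tau \in \F_p^\times\) satisfies \(\alpha + \tau\beta = 0\), and \(z_\tau\) acts on \(\cH_{\alpha,\beta}\) as \(\zeta = e^{-8\pi\ima\alpha/p} \neq 1\). Since \(a_\tau^n\) and \(z_\tau\) generate \(\langle x, y \rangle\), the space \(K_\zeta\) of Proposition~\ref{prop:commutator} for the pair \((a_\tau,c)\) lies in \(\cH_{\alpha,\beta}\). By Proposition~\ref{prop:return}, the restriction of \(f(a_\tau,c)\) to \(\cH_{\alpha,\beta}\) has at least \(|Q|/(pq)\) singular values in \((0,2^{4-n}]\).

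For \(\tau' \neq \tau\), the power \(a_{\tau'}^n\) acts on \(\cH_{\alpha,\beta}\) as a scalar different from one. So \(1 - a_{\tau'}\) is invertible there, with inverse of norm at most \(q\). We use these diagonal entries to clear the corresponding entries of \(U\) and \(U^\top\), and then scale them to \(1\). Apart from an identity block, we are left with
\[ \begin{pmatrix} 1-a_\tau & 0 & 0 \\ 1 & 1-2c & 0 \\ 0 & 1 & 1-a_\tau \end{pmatrix}. \]
Using the two entries \(1\) as pivots turns this into \(\diag(f(a_\tau,c),1,1)\). We have performed \(O(1)\) row and column operations, and these operations and their inverses have norm \(O(q)\). Summing over the \((p-1)^2\) pairs \((\alpha,\beta)\), we conclude that \(A_k\) has at least
\[ \kappa = \frac{(p-1)^2|Q|}{pq} \]
singular values in \((0,q^C2^{-n}]\).

Let \(P_\tau\) be the orthogonal projection onto \(\ker(1-a_\tau) \subset \C Q\). Let \(A'\) arise from \(A_k\) by adding \(P_\tau\) to both entries \(1-a_\tau\), for every \(\tau\). Then \(A' - A_k\) is an orthogonal projection of rank \(r = 2(p-1)|Q|/q\). By Lemma~\ref{lem:compare}, the triangular matrix \(A'\) is invertible with \(\|(A')^{-1}\| = O(q^2)\) and \(\lvert \det A' \rvert \le 2^{|Q|}q^r\). Now Lemma~\ref{lem:linalg}\,\eqref{item:perturb} gives
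\[ \frac{\log \Delta(A_k)}{|Q|} \le \log 2 - \frac{\kappa n}{|Q|} \log 2 + O\!\left(\frac{\log q}{q}\right). \]
Since \(\kappa n/|Q| = (1-1/p)^2\), the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
Let \(\mathfrak g \subset M_d(\Q)\) be the Lie algebra of \(\mathbf G\). The simply connected covering group of \(\mathbf G\) has strong approximation \cite[Theorem~7.12]{PR}, and for almost all \(p\) the covering map identifies the first congruence kernels of the groups of \(\Z_p\)-points. Hence for almost all \(p\), the image of \(G_1\) in \(M_d(\F_p)\) is the reduction of \(\mathfrak g \cap M_d(\Z)\).

Over some number field, the semisimple Lie algebra \(\mathfrak g\) contains an \(\mathfrak{sl}_2\)-triple. Infinitely many primes split completely in this field, and for almost all of them the triple reduces to elements \(X, Y, H\) as in Proposition~\ref{prop:triple}. Finally, \(1 - (1-1/p)^2 \le 2/p\).
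\end{proof}

\section{The lower and upper limit of determinants} \label{sec:full}

\noindent In this last section we use finite groups whose regular representations decompose, entirely or almost entirely, into the cycles of Lemma~\ref{lem:cycle}. Note that if \(Q'\) is a subgroup of a finite group \(Q\) and \(f \in \Z Q'\), then \(\fk_Q(f) = \fk_{Q'}(f)\), because \(\C Q\) is a multiple of the regular representation of \(Q'\).

\subsection{The lower limit}

To produce a cluster point of the net, we must work below an arbitrary finite index normal subgroup, and we know nothing about how \(a\) and \(c\) interact in its quotient. We therefore add two factors. The first one allows fixed vectors of \(a\) only at intervals over which \(c\) is trivial in the unknown quotient. The second one controls how often they actually occur.

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
Let \(a \in G\) map to the generator of a coordinate of the base group of \(\Z \wr \Z\), and let \(c \in G\) map to the shift. Then \(f = f(a,c)\) has determinant \(2\) by Lemma~\ref{lem:infinite}. Every cluster point of the net is the limit along some residual chain. So all cluster points lie in \([1,2]\), by \eqref{eq:semicont} and Lemma~\ref{lem:linalg}\,\eqref{item:integer}.

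Fix \(N_0 \in \mathcal F\) and set \(Q_0 = G/N_0\). Let \(m \ge 2\) be a multiple of the exponent of \(Q_0\), let \(M \ge 1\), and put \(\theta = (1-\frac1m)^M\). Such numbers \(\theta\) are dense in \([0,1]\). So it suffices to find \(N \in \mathcal F\) with \(N \subset N_0\) and \(\fk_{G/N}(f_N)\) arbitrarily close to \(2^\theta\).

Let \(\ell \equiv 1 \bmod m\) be a prime, let \(\gamma\) generate \(\F_\ell^\times\), and set \(L = (\ell-1)M\). Let \(V = \F_\ell^2 \times (\Z/m)^{\Z/L}\), and denote the standard basis of the second factor by \((b_j)_{j \in \Z/L}\). Form \(B = V \rtimes \langle w \rangle\), where \(w\) has order \(L\) and acts by
\[ w^{-1}(x,y)w = (x,\gamma y), \qquad w^{-1}b_jw = b_{j+1}. \]
Since \(V\) is abelian, there is a homomorphism \(G \to \Z \wr \Z \to B\) with \(a \mapsto ((1,1),b_0)\) and \(c \mapsto w\). Let \(Q = Q_0 \times B\) and let \(N\) be the kernel of \(G \to Q\). Then \(N \subset N_0\) and \(\fk_{G/N}(f_N) = \fk_Q(f)\). The order of \(a\) in \(Q\) is \(q = \ell m\).

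The characters \(\xi\) of \(V\) correspond to triples \((\alpha,\beta,\omega) \in \F_\ell \times \F_\ell \times \mu_m^{\Z/L}\), and \(\C Q\) is the orthogonal sum of the spaces \(\cH_\xi = \C Q_0 \otimes \operatorname{Ind}_V^B \xi\). The induced representation has an orthonormal basis \((e_j)_{j \in \Z/L}\) with
\[ ce_j = e_{j+1}, \qquad ae_j = e^{2\pi\ima(\alpha + \beta\gamma^j)/\ell} \, \omega_j \, e_j. \]

Suppose first that \(\alpha\beta \neq 0\). Then \(\alpha + \beta\gamma^j = 0\) holds precisely for \(j\) in one residue class \(j_0\) modulo \(\ell-1\). Choose an orthonormal basis of \(\C Q_0\) consisting of eigenvectors \(v\) of \(a\), with eigenvalues \(\eta_v \in \mu_m\). The vectors
\[ c^i(v \otimes e_{j_0}) = c^iv \otimes e_{j_0+i}, \qquad i \in \Z/L, \]
form an orthonormal basis of \(\cH_\xi\). If \(\ell-1\) does not divide \(i\), then each eigenvalue of \(a\) on \(\C Q_0 \otimes e_{j_0+i}\) is an \(m\)-th root of unity times a nontrivial \(\ell\)-th root of unity. So the vector lies in \(K^\perp\). If \(\ell-1\) divides \(i\), then \(c^iv = v\), and the vector is an eigenvector of \(a\) with eigenvalue \(\eta_v\omega_{j_0+i}\).

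Thus Lemma~\ref{lem:cycle} applies to the cycle of each \(v\). This cycle avoids \(K\) if and only if \(M\) specified coordinates of \(\omega\) differ from \(\eta_v^{-1}\), which happens for the fraction \(\theta\) of all \(\omega\). So the spaces \(\cH_\xi\) with \(\alpha\beta \neq 0\) contribute exactly
\[ \left(1 - \frac1\ell\right)^2 \theta \, \frac{\log(2^L-1)}{L} \]
to \(\log\Delta(h)/|Q|\).

The sum \(\cH'\) of the remaining spaces has dimension at most \(2|Q|/\ell\). It is defined over \(\Q\), because the condition \(\alpha\beta = 0\) is Galois invariant. The operator \(q^2h\) is an integer matrix and \(\|h\| \le 3\). So Lemma~\ref{lem:linalg}\,\eqref{item:integer} gives
\[ \frac{\lvert \log \Delta(h|_{\cH'}) \rvert}{|Q|} \le \frac{2 \dim \cH' \log q}{|Q|} \le \frac{4 \log (\ell m)}{\ell}. \]
Now let \(\ell \to \infty\) with \(m\) and \(M\) fixed. By Lemma~\ref{lem:compare}, \(\fk_Q(f)\) tends to \(2^\theta\).
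\end{proof}

\subsection{The upper limit}

For Theorem~\ref{thm:everychain} we return to the Heisenberg group and place it inside a group all of whose finite quotients induce congruence quotients of \(p\)-power level on it. The proportion \(\frac{p}{p+1}\) that appears in the proof already occurs in \cite{Boschheidgen}.

\begin{proof}[Proof of Theorem~\ref{thm:everychain}]
Let \(\Z_{(p)}\) be the ring of rational numbers with denominator prime to \(p\). The group \(\SL_3(\Z_{(p)})\) is countable and residually finite. Wilson \cite{Wilson} proved that every such group embeds in a residually finite group with two generators. Let \(G\) be such an overgroup. Consider the elementary matrices \(a = e_{12}(1)\), \(c = e_{23}(1)\) and \(z = e_{13}(1)\). Then \(ac = caz\), and \(z\) commutes with \(a\) and \(c\). By Lemma~\ref{lem:infinite}, \(f = f(a,c)\) has determinant \(2\).

Let \(N \in \mathcal F\). The element \(a\) lies in a subgroup isomorphic to \((\Z_{(p)},+)\), all of whose finite quotients are \(p\)-groups. So its order in \(G/N\) is a power \(q = p^k\). The elements \(a\), \(c\) and \(z\) are conjugate in \(\SL_3(\Z)\), so all three have order \(q\) in \(G/N\). Hence the subgroup \(Q\) of \(G/N\) generated by \(a\) and \(c\) is a quotient of the Heisenberg group over \(\Z/q\), and the quotient map is injective on the center. Every nontrivial normal subgroup of a finite \(p\)-group meets the center nontrivially. So \(Q\) is the Heisenberg group over \(\Z/q\).

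Inducing the characters of \(\langle a, z \rangle\), we decompose \(\C Q\) into \(q^2\) summands indexed by \((\alpha,\beta) \in (\Z/q)^2\). Each has an orthonormal basis \((e_j)_{j \in \Z/q}\) with
\[ ce_j = e_{j+1}, \qquad ae_j = e^{2\pi\ima(\alpha + \beta j)/q} e_j. \]
This cycle meets \(K\) if and only if \(\alpha\) is a multiple of \(\beta\). Sorting the \(\beta\) by their order, we find that the proportion of such pairs is
\[ \frac1{q^2} \left( 1 + \sum_{i=1}^k (p^i - p^{i-1})p^i \right) = \frac{p + q^{-2}}{p+1}. \]
For \(q \ge 2\), Lemmas~\ref{lem:compare} and~\ref{lem:cycle} therefore give
\[ \left\lvert \log \fk_{G/N}(f_N) - \frac{1-q^{-2}}{p+1} \cdot \frac{\log(2^q-1)}{q} \right\rvert \le \frac{6\log q}{q}. \]
Since \(a\) has infinite order and \(G\) is residually finite, \(q\) tends to infinity along \(\mathcal F\) and along every residual chain. So the determinants tend to \(2^{1/(p+1)}\).
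\end{proof}

\end{document}
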